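\documentclass[a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsthm,amssymb,amsmath}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\renewcommand{\subset}{\subseteq}
\renewcommand{\emptyset}{\varnothing}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\B}{\mathsf{B}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\av}[1]{\langle #1\rangle}
\numberwithin{equation}{section}

\title[Extinction time on random regular graphs]{Critical window and exponential rate for the contact process on random regular graphs}
\author{Claude}
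\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\tau_n$ be the extinction time of the contact process on a random $(d+1)$-regular graph with $n$ vertices, and let $\lambda_1$ be the lower critical value of the $(d+1)$-regular tree. Mourrat and Valesin showed that $\tau_n$ is logarithmic in $n$ below $\lambda_1$ and exponential above it. We obtain a limit theorem for $\tau_n$ at every infection rate. Above $\lambda_1$, $n^{-1}\log\tau_n$ converges to a constant. At $\lambda_1$, and throughout a window of width $n^{-1/2}$, $\tau_n/\sqrt n$ converges in distribution to the absorption time of a logistic Feller diffusion started from infinity. We also find sharp first-order asymptotics on both sides of the window.
\end{abstract}
\maketitle

\section{Introduction}

In the contact process with parameter $\lambda>0$ on a graph $G=(V,E)$, each infected vertex recovers at rate $1$ and sends the infection along each of its edges at rate $\lambda$. We write $\xi^A_t$ for the set of vertices infected at time $t$ when the initial set is $A$, and $\tau^A=\inf\{t:\xi^A_t=\emptyset\}$ for the \emph{extinction time}. A general reference is \cite{lig}.

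Fix $d\ge2$. Let $\T$ be the infinite $(d+1)$-regular tree, with root $o$, and let $\lambda_1$ be the threshold for global survival on $\T$. For the process on $\T$, put $m_t=\E|\xi^o_t|$. By \cite{msz} (see also \cite[Section I.4]{lig}), there is a continuous function $r=r(\lambda)$ such that
\begin{equation}\label{e:msz}
e^{rt}\le m_t\le C(d)\,e^{rt}\qquad(t\ge0).
\end{equation}
Moreover, $r(\lambda_1)=0$ and $r(\lambda)<0$ for $\lambda<\lambda_1$.

For $(d+1)n$ even, let $G_n$ be the random graph obtained by giving $d+1$ half-edges to each of $n$ vertices and matching all half-edges uniformly at random. We denote by $\tau_n$ the extinction time on $G_n$ when every vertex is initially infected. Our starting point is the following result.

\begin{thm}[Mourrat and Valesin \cite{mv}]\label{t:mv}
Let $d\ge3$. If $\lambda<\lambda_1$, then $\P[\tau_n<C\log n]\to1$ for some $C<\infty$. If $\lambda>\lambda_1$, then $\P[\tau_n>e^{cn}]\to1$ for some $c>0$.
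\end{thm}

For fixed $\lambda>\lambda_1$, Lalley and Su \cite{ls} proved a cutoff for the spread of the infection and identified its metastable density, and Su \cite{su} studied metastability. The threshold for exponential survival has since been identified for general configuration models \cite{nns,jlm}.

Two questions are left open by these works. The first is what happens at and near $\lambda_1$. The second is whether $n^{-1}\log\tau_n$ converges. Such convergence is known for boxes, truncated trees and several self-similar random graphs; see Schapira and Valesin \cite{sv} and the references there. They raise the question for the configuration model, which their block decomposition does not cover. We answer both questions for $G_n$.

\begin{thm}\label{t:fixed}
Let $d\ge2$ and fix $\lambda>0$.
\begin{itemize}
\item[(a)] If $\lambda<\lambda_1$, then $\tau_n/\log n\to1/|r(\lambda)|$ in probability.
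\item[(b)] If $\lambda=\lambda_1$, then $\tau_n/\sqrt n$ converges in distribution to a random variable with values in $(0,\infty)$.
\item[(c)] If $\lambda>\lambda_1$, then $n^{-1}\log\tau_n\to I(\lambda)$ in probability, for a constant $I(\lambda)\in(0,\infty)$. Moreover, every sequence of $(d+1)$-regular graphs on $n$ vertices satisfies $\limsup n^{-1}\log\E[\tau^V]\le I(\lambda)$.
\end{itemize}
\end{thm}

The second result describes the passage between the three regimes. It involves constants $\alpha,b,\sigma>0$ that depend only on $d$ and are defined in Proposition~\ref{p:tree}. For $\theta\in\mathbb R$, consider the logistic Feller diffusion
\begin{equation}\label{e:sde}
dX_s=(\alpha\theta X_s-bX_s^2)\,ds+\sigma\sqrt{X_s}\,dB_s .
\end{equation}
As $X_0\uparrow\infty$, its hitting time of $0$ increases in law to an almost surely finite random variable $\mathsf T_\theta$; see \cite{lam}.

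\begin{thm}\label{t:window}
Let $d\ge2$ and $\lambda=\lambda_1+\eps_n$, where $\eps_n\to0$.
\begin{itemize}
\item[(a)] If $\eps_n\sqrt n\to-\infty$, then $\dfrac{|\eps_n|\,\tau_n}{\log(\eps_n^2n)}\to\dfrac1\alpha$ in probability.
\item[(b)] If $\eps_n\sqrt n\to\theta\in\mathbb R$, then $\tau_n/\sqrt n\to\mathsf T_\theta$ in distribution.
\item[(c)] If $\eps_n\sqrt n\to+\infty$, then $\dfrac{\log(\eps_n\tau_n)}{\eps_n^2n}\to\dfrac{\alpha^2}{b\sigma^2}$ in probability.
\end{itemize}
\end{thm}

Theorem~\ref{t:fixed}(b) is the case $\eps_n=0$. Letting $\eps_n$ tend to $0$ slowly in part (c), we also obtain
\begin{equation}\label{e:Iquad}
I(\lambda)\sim\frac{\alpha^2}{b\sigma^2}(\lambda-\lambda_1)^2\qquad\text{as }\lambda\downarrow\lambda_1 .
\end{equation}
We have no closed formula for the constants, and we do not study the fluctuations of $\tau_n$ outside the window.

For the mean-field SIS epidemic, the limit \eqref{e:sde} was found by Dolgoarshinnykh and Lalley \cite{dl}. There the number of infected vertices is a Markov chain. On $G_n$ it is not, and the infected set stays locally clustered even when its density is tiny. On $\T$ itself, mean-field exponents are known through the triangle condition \cite{bw,sch}.

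\medskip

Let us describe the proofs. Theorem~\ref{t:fixed}(c) rests on a comparison inequality: the probability of extinction by a given time on a $k$-fold cover of $G$ is at most the $k$-th power of the same probability on $G$. We prove this for a time-discretised process, and deduce that the quenched and annealed extinction probabilities have the same exponential rate. The strategy, and one lemma, come from Ruozzi's work \cite{ruo} on log-supermodular graphical models, which builds on Vontobel's counting of covers \cite{von}. The transition weights of the contact process are not log-supermodular, so Ruozzi's theorem does not apply directly. We use instead an induction that exploits monotonicity in the initial set.

For Theorem~\ref{t:window}, we construct a function of the infected set that evolves approximately as a one-dimensional diffusion (Theorem~\ref{t:key}). It is a time average of the expected future number of infections. By duality, its drift can be computed from the process on $\T$ and a random covering map. The input needed on $\T$ is an ergodic theorem, which we prove by a Harnack-type argument. Its objects are close to the eigenmeasures of Swart \cite{swa}, and our formula for $\alpha$ is analogous to one of Sturm and Swart \cite{ss} for subcritical processes.

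Sections~\ref{s:super}, \ref{s:crit} and \ref{s:sub} treat the supercritical, critical and subcritical regimes respectively.

\subsection{Notation.}
Graphs may have loops and parallel edges. Every edge, including a loop, has two orientations, and $\sum_{v\sim u}$ runs over the oriented edges leaving $u$. We write $\bar A$ for the union of $A$ and its neighbours, $\B_R(x)$ for a ball, and $|xy|$ for the distance in $\T$. The symbol $\xi_t$, without superscript, always denotes the process on $\T$ started from $o$.

Let $\omega_x(A)$ be the rate at which $x$ changes state in the configuration $A$. It vanishes for $x\notin\bar A$. For a function $f$ of finite sets, put
\begin{gather*}
P_tf(A)=\E f(\xi^A_t),\qquad \nabla_xf(A)=f(A\triangle\{x\})-f(A),\\
\cL f=\sum_x\omega_x\nabla_xf,\qquad\Gamma f=\sum_x\omega_x(\nabla_xf)^2 .
\end{gather*}
We also set $H_t(A)=\E|\xi^A_t|$ and $p_t(x,y)=\P[y\in\xi^x_t]$. For $A,B\subset\T$ and $w\in(0,1)$, let
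\[
W_w(A,B)=\sum_{x\in A,\,y\in B}w^{|xy|}.
\]
The constants $c,C\in(0,\infty)$ may change from line to line. They depend only on $d$, and in Section~\ref{s:super} also on $\lambda$, unless other dependence is indicated.

\subsection{Graphical construction and covering maps.}
We use the standard construction by Poisson recovery marks and transmission arrows. It gives additivity, $\xi^{A\cup B}_t=\xi^A_t\cup\xi^B_t$, and duality, $\P[\xi^A_t\cap B\ne\emptyset]=\P[\xi^B_t\cap A\ne\emptyset]$. The Harris inequality and the BK inequality \cite{bg} both hold.

The BK inequality yields tree-graph bounds in the manner of Aizenman and Newman \cite{an}. Let
\[
\chi_s(u;x,y)=\lambda\sum_{v\sim u}\big[p_s(u,x)p_s(v,y)+p_s(v,x)p_s(u,y)\big].
\]
Two infection paths can split or merge only at an arrow. Decomposing at their last meeting, we get for $x\ne y$
\begin{equation}\label{e:split}
\P[x,y\in\xi^z_t]\le\int_0^t\sum_up_{t-s}(z,u)\chi_s(u;x,y)\,ds .
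\end{equation}
Decomposing at their first meeting, if there is one, we get for $x\ne y$ and $F\ge0$
\begin{multline}\label{e:merge}
\E\sum_{x'\in\xi^x_t,\,y'\in\xi^y_t}F(x',y')\le\sum_{x',y'}p_t(x,x')p_t(y,y')F(x',y')\\
+\int_0^t\sum_u\chi_s(u;x,y)\;\E\sum_{x',y'\in\xi^u_{t-s}}F(x',y')\,ds .
\end{multline}
By \eqref{e:msz} and \eqref{e:split}, for $\lambda\le2\lambda_1$,
\begin{equation}\label{e:second}
\E|\xi_t|^2\le Ce^{rt}\Big(1+\int_0^te^{rs}ds\Big).
\end{equation}

Let $G$ be a $(d+1)$-regular graph on $n$ vertices. Define a \emph{random covering} $g:\T\to G$ by choosing $g(o)$ uniformly and then, moving away from $o$, assigning the unused half-edges at each vertex by a uniform bijection. We take $g$ independent of the graphical constructions. Its law is invariant under the automorphisms of $\T$. Given the image of an oriented edge, the restrictions of $g$ to the two sides of that edge are independent.

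We use the following coupling from \cite[Section 3]{mv}. Suppose that $g$ is injective on $B\subset\T$. Define $\zeta_t\subset\xi^B_t$ by starting from $B$ and ignoring an arrow into $v$ whenever another vertex with the same image as $v$ belongs to $\zeta$. Then $g$ is injective on $\zeta_t$, and $g(\zeta_t)$ is the contact process on $G$ started from $g(B)$. In particular, the size of the process on $G$ started from one vertex is dominated by $|\xi_t|$.

\begin{lem}\label{l:good}
There are $\rho\in(1/d,1)$ and $C$ such that, with probability tending to $1$, the random covering of $G_n$ has the following properties.
\begin{itemize}
\item[(G1)] If $X$ and $X'$ are functions of the restrictions of $g$ to $\B_R(x)$ and $\B_R(y)$ respectively, then $|\operatorname{Cov}(X,X')|\le C\rho^{|xy|-2R}\|X\|_2\|X'\|_2$.
\item[(G2)] $\P[g(x)=g(y)]\le(\log n)^4/n$ for all $x\ne y$.
\end{itemize}
\end{lem}

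We call a graph with these properties \emph{good}. If $A\subset V$ has density $\beta=|A|/n$, then (G1) gives
\begin{equation}\label{e:mix}
\begin{gathered}
\P[g(x),g(y)\in A]\le\beta^2+C\beta\rho^{|xy|},\\
\P[g(y)=v'\mid g(x)=v]\le1/n+C\rho^{|xy|}.
\end{gathered}
\end{equation}
We fix $\ell=\lceil C\log n\rceil$ so that the last bound is at most $2/n$ when $|xy|>\ell$.

\begin{proof}
By Friedman's theorem \cite{fri} (see \cite{bor} for the matching model), there is $\gamma>0$ such that, with probability tending to $1$, simple random walk on $G_n$ has norm at most $1-\gamma$ on functions of mean zero.

Along a geodesic, $g$ is a stationary non-backtracking walk on oriented edges. Let $M$ be its transition operator, and let $\Pi$ be the orthogonal projection onto functions of the tail of an edge. Write $f=\Pi f+f_1$ with $\Pi f=f_0\circ\mathrm{tail}$. Then $Mf(e)=f_0(\mathrm{head}(e))-f_1(\bar e)/d$, where $\bar e$ is the reversal of $e$. So, for $f$ of mean zero,
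\[
\|Mf\|^2=\|\Pi f\|^2+\|f_1\|^2/d^2,\qquad\|\Pi Mf\|\le(1-\gamma)\|f\|+\|f_1\|/d .
\]
Let $\|f\|=1$. If $\|f_1\|\ge\gamma/2$, the identity gives $\|Mf\|\le1-c$. Otherwise $\|\Pi Mf\|\le1-\gamma/2$, and the identity applied to $Mf$ gives $\|M^2f\|\le1-c$. Thus $M^k$ has norm at most $C\rho^k$ on functions of mean zero. Conditioning on the edges by which the geodesic from $x$ to $y$ leaves $\B_R(x)$ and enters $\B_R(y)$ proves (G1).

For $|xy|>\ell$, (G2) follows from \eqref{e:mix}. If we reveal the matching along the walk, we see that a walk of length $k\le\ell$ revisits a vertex with annealed probability at most $Ck^2/n$. Sum over $k\le\ell$ and apply Markov's inequality.
\end{proof}

\section{Supercritical regime}\label{s:super}

In this section we prove Theorem~\ref{t:fixed}(c). For a finite graph $G$, let $u_t(A)=\P[\xi^A_t=\emptyset]$ and $u_t(G)=u_t(V)$. The main step is the following theorem.

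\begin{thm}[Cost of extinction in bounded time]\label{t:cost}
For each $t>0$ there is $I_t\in[0,\infty)$ such that $-n^{-1}\log u_t(G_n)\to I_t$ in probability. Every $(d+1)$-regular graph $G$ on $n$ vertices satisfies $u_t(G)\ge\frac12e^{-nI_t}$.
\end{thm}

We define $I=I(\lambda)=\inf_tI_t$. To pass from bounded to exponential times, we need to know that a large infected set quickly catches up with the process started from $V$.

\begin{lem}\label{l:catch}
For each $\kappa>0$ there are $T,c_\kappa>0$ such that, on every large good graph and for every $A$ with $|A|\ge\kappa n$,
\[
\P\big[|\xi^V_T\setminus\xi^A_T|>\kappa n\big]\le e^{-c_\kappa n}.
\]
\end{lem}

\begin{proof}
For finite $B\subset\T$, Chebyshev's inequality and \eqref{e:mix} give
\[
\P[g(B)\cap A=\emptyset]\le\frac{CW_\rho(B,B)}{\kappa|B|^2}.
\]
The right side tends to $0$ as $|B|\to\infty$, since $\T$ has bounded degree. Also, $\P[0<|\xi_T|\le k]\le C_k\P[T<\tau^o\le T+1]\to0$ as $T\to\infty$. So we can fix $T$ with $\P[\xi_T\ne\emptyset,\ g(\xi_T)\cap A=\emptyset]\le\kappa/4$ for all the sets $A$ under consideration. Then fix $R$ such that the process on $\T$ leaves $\B_R(o)$ by time $T$ with probability at most $\kappa/4$.

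For $x\in V$, let $\iota_x$ be the indicator that the dual process from $(x,T)$ leaves $\B_R(x)$, or reaches time $0$ without meeting $A$ at that time. Then $|\xi^V_T\setminus\xi^A_T|\le\sum_x\iota_x$. By (G2), $\E\sum_x\iota_x\le(\kappa/2+o(1))n$. The variables $\iota_x$ can be split into a bounded number of independent families, so Hoeffding's inequality concludes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:fixed}(c)]
By monotonicity and the Markov property,
\[
\E[\tau^V]\le t/u_t(G)\le2te^{nI_t}
\]
for every regular $G$ and every $t$. This gives both upper bounds.

For the lower bound, note that $u_s(D)\ge e^{-C|D|}$ for $s\ge1$: it suffices that each vertex of $D$ recovers and sends no arrow before time $1$. By the Harris inequality,
\begin{equation}\label{e:lip}
u_s(A)\le e^{C|D|}u_s(A\cup D)\qquad(s\ge1).
\end{equation}
Fix $\kappa>0$, take $T$ and $c_\kappa$ from Lemma~\ref{l:catch}, and choose an integer $k$ with $c_\kappa k>I$. Let $M=\min\{m:|\xi^V_{mT}|<\kappa n\}$. Then
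\[
\P[M=m]\le e^{C\kappa n}\,\P[M\ge m,\ \xi^V_{mT+1}=\emptyset].
\]
For $m\le k$, the last probability is at most $u_{kT+1}(G)$.

Let $m>k$. Denote by $Z_j$ the state at time $jT$ of the process restarted from $V$ at time $(j-1)T$. Call $j$ \emph{successful} if $|Z_j\setminus\xi^V_{jT}|\le\kappa n$. By Lemma~\ref{l:catch}, the probability that $M\ge m$ and no $j\in(m-k,m]$ is successful is at most $e^{-c_\kappa kn}$. For each such $j$, \eqref{e:lip} gives
\begin{align*}
\P[j\text{ successful},\ \xi^V_{mT+1}=\emptyset]&\le e^{C\kappa n}\,\E\big[u_{(m-j)T+1}(Z_j)\big]\\
&\le e^{C\kappa n}u_{kT+1}(G).
\end{align*}
With probability tending to $1$, $G_n$ is good and $u_{kT+1}(G_n)\le e^{-(I-\kappa)n}$. On such graphs, $\P[M=m]\le(k+1)e^{-(I-C\kappa)n}$ for all $m$, with $C$ independent of $\kappa$. Since $M\le\lceil\tau^V/T\rceil$ and $\kappa$ is arbitrary, $n^{-1}\log\tau_n\to I$.

Finally, $I$ is nondecreasing in $\lambda$. It is therefore positive for all $\lambda>\lambda_1$ by \eqref{e:Iquad}, whose proof uses only the convergence just obtained and Theorem~\ref{t:window}(c). For $d\ge3$, positivity is also part of Theorem~\ref{t:mv}.
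\end{proof}

We turn to Theorem~\ref{t:cost}. A function $f\ge0$ of sets is \emph{log-supermodular} if $f(A)f(B)\le f(A\cup B)f(A\cap B)$ for all $A,B$. Write $[k]=\{1,\dots,k\}$.

\begin{lem}[{Ruozzi \cite[Section 3.1]{ruo}}]\label{l:ruozzi}
Let $f$ be log-supermodular on the subsets of $[k]$, and let $a_i,b_i\ge0$. If $f(Y)\le\prod_{i\le|Y|}a_i\prod_{i>|Y|}b_i$ for every $Y$, then $\sum_Yf(Y)\le\prod_i(a_i+b_i)$.
\end{lem}

Consider a finite directed acyclic graph whose edges $e$ are open independently with probabilities $p_e$, together with a target set of vertices. Let $u(A)$ be the probability that no open directed path, possibly of length zero, leads from $A$ to the target.

A \emph{$k$-lift} replaces each vertex $x$ by $\{x\}\times[k]$, and each edge $e=(x,y)$ by a perfect matching from $\{x\}\times[k]$ to $\{y\}\times[k]$. The new edges are open independently with probability $p_e$. The new target consists of all vertices above the old one. Let $u'$ be the corresponding function on the lift. For a set $A'$ in the lift, let $A^{[i]}$ be the set of $x$ such that $A'$ has at least $i$ points above $x$.

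\begin{prop}[Lifts]\label{p:lift}
The function $u$ is log-supermodular, and every $k$-lift satisfies
\begin{equation}\label{e:lift}
u'(A')\le\prod_{i=1}^ku(A^{[i]}).
\end{equation}
\end{prop}

The first assertion is a case of an inequality of van den Berg and Kahn \cite{vdbk} (see also \cite{bhk}). We obtain it along the way.

\begin{proof}
Both assertions are clear when there are no edges. Otherwise, choose an edge $e=(x,y)$ such that $x$ has no incoming edge, and put $p=p_e$. Let $u_0$ and $u_0'$ be the functions obtained by deleting $e$ and its lifts. Then $u(A)=u_0(A)$ if $x\notin A$, and
\[
u(A)=(1-p)u_0(A)+p\,u_0(A\cup\{y\})\qquad\text{if }x\in A .
\]
We claim that if $u'_0$ is log-supermodular and \eqref{e:lift} holds for $(u_0,u_0')$, then it holds for $(u,u')$.

Let $A'$ have $j$ points above $x$ and $m$ points above $y$. If $i\le m$ or $i>j$, then $u(A^{[i]})=u_0(A^{[i]})$. Since $u'\le u_0'$, this settles the case $j\le m$.

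If $j>m$, choose a set $S$ of $j-m$ vertices outside $A'$ that are endpoints of lifts of $e$ starting in $A'$. Closing all other lifts of $e$ can only increase $u'$. Hence
\[
u'(A')\le\sum_{Y\subset S}f(Y),\qquad f(Y)=p^{|Y|}(1-p)^{|S|-|Y|}u_0'(A'\cup Y).
\]
The function $f$ is log-supermodular. By \eqref{e:lift} for $(u_0,u_0')$,
\[
f(Y)\le\prod_{i\notin(m,j]}u_0(A^{[i]})\prod_{m<i\le m+|Y|}p\,u_0(A^{[i]}\cup\{y\})\prod_{m+|Y|<i\le j}(1-p)u_0(A^{[i]}).
\]
Lemma~\ref{l:ruozzi} now proves the claim.

Apply the claim first to the lift made of two disjoint copies. For this lift, \eqref{e:lift} says exactly that $u$ is log-supermodular, and $u_0'$ is log-supermodular whenever $u_0$ is. Induction on the number of edges thus proves the first assertion for all directed acyclic graphs, including all lifts. A second induction proves \eqref{e:lift}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:cost}]
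Cut $[0,t]$ into $L$ intervals of length $\delta$. Define an oriented percolation on $V\times\{0,\dots,L\}$ as follows. The edge $(v,j-1)\to(v,j)$ is open if $v$ has no recovery mark in the $j$-th interval. Each oriented edge from $v$ to $v'$ gives an edge $(v,j-1)\to(v',j)$, which is open if it carries an arrow in that interval. Let $u^\delta(G)$ be the probability that level $0$ is not connected to level $L$.

\medskip\noindent\emph{Step 1: the discrete model.}
Give each vertex a label $\mathsf s=(\mathsf s_0;\mathsf s_1,\dots,\mathsf s_{d+1})$ with entries in $\{0,1\}^{L+1}$. The entry $\mathsf s_0$ represents its own infection history, and $\mathsf s_i$ the history of the neighbour across its $i$-th half-edge. That half-edge is said to carry the pair $(\mathsf s_0,\mathsf s_i)$. A labelling is \emph{compatible} with $G$ if matched half-edges carry mirrored pairs. Given the state at one level, the vertices at the next level are infected independently. Therefore
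\[
u^\delta(G)=\sum_{\text{compatible labellings}}\ \prod_v\psi(\mathsf s^v).
\]
Here $\psi$ is the product of the transition probabilities of $\mathsf s_0$, times the indicator that $\mathsf s_0$ starts at $1$ and ends at $0$. It is symmetric in $\mathsf s_1,\dots,\mathsf s_{d+1}$.

For a law $\mu$ on labels with $\psi>0$, let $\nu$ be the law of $(\mathsf s_0,\mathsf s_i)$ with $i$ uniform, and set
\[
\mathcal B(\mu)=\Ent(\mu)+\mu(\log\psi)-\tfrac{d+1}2\Ent(\nu),
\]
where $\Ent$ is Shannon entropy. Let $\mathcal B_\delta$ be the supremum of $\mathcal B(\mu)$ over rational $\mu$ for which $\nu$ is symmetric. Averaging $\mu$ over the permutations of the last $d+1$ entries does not decrease $\mathcal B$. We may therefore restrict the supremum to laws invariant under these permutations.

There are at most $e^{n\Ent(\mu)}$ labellings of $n$ vertices with empirical law $\mu$. None is compatible with $G_n$ unless $\nu$ is symmetric. In that case, with $n'=(d+1)n$, each is compatible with probability
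\[
\frac{\prod_{\mathsf a<\mathsf b}(n'\nu(\mathsf a,\mathsf b))!\,\prod_{\mathsf a}(n'\nu(\mathsf a,\mathsf a)-1)!!}{(n'-1)!!}=e^{-\frac{n'}2\Ent(\nu)+O(\log n)},
\]
or with probability zero if some $n'\nu(\mathsf a,\mathsf a)$ is odd. There are polynomially many empirical laws, so
\begin{equation}\label{e:annealed}
\E\,u^\delta(G_n)\le e^{n\mathcal B_\delta+O(\log n)}.
\end{equation}

Now fix any $(d+1)$-regular $G$ on $n$ vertices and a permutation-invariant $\mu$ as above. Let $G'$ be a random $k$-fold cover of $G$, with an independent uniform bijection between the fibres of each pair of matched half-edges. We let $k\to\infty$ along multiples of the denominators of $\mu$. There are $e^{kn\Ent(\mu)+o(k)}$ labellings with empirical law $\mu$ in every fibre. For such a labelling, each of the $(d+1)n/2$ bijections is compatible with probability
\[
\frac{\prod_{\mathsf a,\mathsf b}(k\nu(\mathsf a,\mathsf b))!}{k!}=e^{-k\Ent(\nu)+o(k)} .
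\]
Thus $\E\,u^\delta(G')\ge e^{kn\mathcal B(\mu)+o(k)}$. The space-time graph of $G'$ is a $k$-lift of that of $G$, so $u^\delta(G')\le u^\delta(G)^k$ by Proposition~\ref{p:lift}. It follows that
\begin{equation}\label{e:bethe}
u^\delta(G)\ge e^{n\mathcal B_\delta}\qquad\text{for every }G .
\end{equation}
By \eqref{e:annealed}, \eqref{e:bethe} and Markov's inequality, $n^{-1}\log u^\delta(G_n)\to\mathcal B_\delta$ in probability.

\medskip\noindent\emph{Step 2: removing the discretisation.}
Constants in this step may depend on $t$. Let $S$ be the random set of vertices touched by at least two marks or arrows in one of the intervals. On the graph $G-S$, the discrete and continuous processes agree at multiples of $\delta$. Each vertex belongs to $S$ with probability at most $C\delta$, independently for non-adjacent vertices. Hence
\[
\P[|S|>\kappa n]\le2^n(C\delta)^{\kappa n/(d+2)} .
\]
For a deterministic set $S_0$, we can require that every vertex of $S_0$ has a recovery mark and is touched by no arrow. This shows that $u_t(G)\ge c^{|S_0|}u_t(G-S_0)$, and in particular $u_t(G)\ge c^n$. The same bounds hold for $u^\delta$. Extinction on $G$ implies extinction on $G-S$, so
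\[
u^\delta(G)\le\P[|S|>\kappa n]+u_t(G)\sum_{|S_0|\le\kappa n}c^{-|S_0|},
\]
and the same holds with $u^\delta$ and $u_t$ exchanged. For small $\delta$, the first term is at most $c^n/2$. Consequently, for every $\kappa'>0$ and all small enough $\delta$,
\[
|\log u_t(G)-\log u^\delta(G)|\le\kappa'n+\log2\qquad\text{for every }G.
\]
By Step 1, $\mathcal B_\delta$ has a limit $-I_t$ as $\delta\to0$, and both assertions follow.
\end{proof}

\section{Critical regime}\label{s:crit}

In this section we prove parts (b) and (c) of Theorem~\ref{t:window}. We state the two main ingredients and deduce the theorem from them. We then prove the ingredients.

Let $w_0=d^{-3/4}$ and $W=W_{w_0}$. Let $\cQ$ be the space of automorphism-invariant functions $q$ on finite subsets of $\T$ with $q(\emptyset)=0$ and $[q]<\infty$. Here $[q]$ is the least constant such that, for all $A,B,B'$,
\[
|q(A\cup B\cup B')-q(A\cup B)-q(A\cup B')+q(A)|\le[q]\,W(B,B').
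\]
Taking $B$ and $B'$ to be singletons gives $|\nabla_xq|\le[q]$ and $|\nabla_x\nabla_yq|\le[q]w_0^{|xy|}$ for $x\ne y$. Put $\|q\|=\sup_{A\ne\emptyset}|q(A)|/|A|$, so that $\|q\|\le[q]$. Let $\bar\cQ$ be the closure of $\cQ$ for this norm.

We call $q$ \emph{local with range $R$} if $q(A)=\sum_xF(A\text{ seen from }x)$, where $F$ depends only on $A\cap\B_R(o)$, is invariant under the automorphisms fixing $o$, and vanishes at $\emptyset$. In this case $[q]\le C_R\sup|F|$.

\begin{prop}[The process on the tree]\label{p:tree}
There are a function $h\in\cQ$ and a linear functional $q\mapsto\av q$ on $\bar\cQ$, with $|\av q|\le\|q\|$ and $\av{\,|\cdot|\,}=1$, such that the following hold.
\begin{itemize}
\item[(i)] As $t\to\infty$ and $\lambda\to\lambda_1$, $\|e^{-rt}P_tq-\av qh\|\to0$ for every $q\in\bar\cQ$. The convergence is uniform over $[q]\le1$.
\item[(ii)] At $\lambda_1$, we have $\Gamma h\in\bar\cQ$ and $\|\Gamma H_t-\Gamma h\|\to0$ as $t\to\infty$. The constants
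\[
a=h(\{o\}),\qquad\sigma^2=\av{\Gamma h},\qquad b=\sigma^2/(2a)
\]
are positive.
\item[(iii)] As $t\to\infty$ and $\lambda\to\lambda_1$ with $|r|t\le1$, uniformly over $[q]\le1$,
\[
\E[q(\xi_t)^2]=\av q^2a\sigma^2\int_0^te^{r(2t-s)}ds+o(t).
\]
\item[(iv)] The derivative $\alpha=r'(\lambda_1)$ exists and is positive.
\item[(v)] For $\lambda$ near $\lambda_1$, $\ \vartheta_t:=\P[\xi_t\ne\emptyset]\le Cr/(1-e^{-rt})$, read as $C/t$ if $r=0$. In particular, $\vartheta_t\le C(1/t+|r|)$.
\end{itemize}
\end{prop}

For the rest of the section we fix a sequence $\lambda=\lambda_n\to\lambda_1$ and a deterministic sequence of good graphs on $n$ vertices. By Lemma~\ref{l:good}, it suffices to prove Theorem~\ref{t:window} along every such sequence. Set
\[
\eta=\max(|r|,n^{-1/2}),\qquad N=\eta n .
\]
The relevant time scale will be $1/\eta$, and the relevant number of infections $N$.

\begin{thm}[Reduction to one dimension]\label{t:key}
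For large $n$, there are functions $Y\ge0$ and $Q$ on the subsets of $V$, vanishing at $\emptyset$, with $|\nabla_xY|\le C$ and $|\nabla_xQ|\le\eta^{-1/2}$, such that the following holds for each fixed $K>0$. Uniformly over the sets $A$ with $Y(A)\le KN$, we have $|A|\le CKN$ for large $n$, and
\begin{align}
\cL Y(A)&=rY(A)-bY(A)^2/n+o(\eta N),\label{e:drift}\\
\Gamma Y(A)+\cL Q(A)&=\sigma^2Y(A)+o(N).\label{e:qv}
\end{align}
\end{thm}

The function $Q$ is a corrector in the sense of the perturbed test function method. Note that the theorem implies $Y(V)/N\to\infty$.

\begin{proof}[Proof of Theorem~\ref{t:window}(b)]
Here $r\sqrt n\to\alpha\theta$, and $N$ is of order $\sqrt n$. Suppose that $Y(A_n)/\sqrt n\to x\ge0$. Let $X^n_s=Y(\xi^{A_n}_{s\sqrt n})/\sqrt n$, stopped when it exceeds a fixed level. Its jumps are $O(n^{-1/2})$. By \eqref{e:drift}, its compensator is $\int_0^s(\alpha\theta X^n_u-b(X^n_u)^2)\,du+o(1)$. By \eqref{e:qv}, the bracket of its martingale part is
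\[
\sigma^2\int_0^sX^n_u\,du-\frac1n\int_0^{s\sqrt n}\cL Q(\xi^{A_n}_t)\,dt+o(1).
\]
The second integral is an increment of $Q$, which is $O(n^{3/4})$, minus a martingale of variance $O(n^{3/2})$. After division by $n$, it tends to $0$ locally uniformly in probability. Equation \eqref{e:sde} is well posed, so by \cite[Theorem 7.4.1]{ek}, $X^n$ converges in law to its solution $X$ started from $x$.

Let $\mathsf T^x$ be the absorption time of $X$. Since $Y(\emptyset)=0$,
\[
\liminf_n\P[\tau^{A_n}>s\sqrt n]\ge\P[\mathsf T^x>s].
\]
Let $s'<s$ and $\kappa>0$. If $X^n_{s'}<\kappa$, then at most $C_\theta\kappa\sqrt n$ vertices are infected at time $s'\sqrt n$. By Proposition~\ref{p:tree}(v), they survive until time $s\sqrt n$ with probability $O(\kappa)$. Letting $\kappa\to0$, we get
\begin{equation}\label{e:upperT}
\limsup_n\P[\tau^{A_n}>s\sqrt n]\le\P[\mathsf T^x>s']\le\P[\mathsf T_\theta>s'].
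\end{equation}

Since $Y$ has bounded increments and $Y(V)/\sqrt n\to\infty$, every $x$ can be obtained from some sequence $A_n$. By monotonicity, $\liminf\P[\tau^V>s\sqrt n]\ge\P[\mathsf T_\theta>s]$.

Conversely, duality gives $\E|\xi^V_{\kappa\sqrt n}|\le n\vartheta_{\kappa\sqrt n}=O(\sqrt n)$, so $Y(\xi^V_{\kappa\sqrt n})/\sqrt n$ is tight. By passing to subsequences, \eqref{e:upperT} holds uniformly over initial sets with $Y\le K\sqrt n$. The Markov property then yields $\limsup\P[\tau^V>s\sqrt n]\le\P[\mathsf T_\theta>s-2\kappa]$ for every $\kappa>0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:window}(c)]
Now $\eta=r\sim\alpha\eps_n$ and $\Lambda:=r^2n\to\infty$. We must show that $\Lambda^{-1}\log(r\tau^V)\to1/(b\sigma^2)$. Write $x=Y(A)/N$ and
\[
v(x)=2(1-bx)/\sigma^2,\qquad\text{so that}\quad\int_0^{1/b}v=\frac1{b\sigma^2}.
\]
For a smooth nondecreasing function $U$ with $U(0)=0$, let
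\[
\Theta(A)=\exp\big(-\Lambda U(x)+\tfrac12r^2U'(x)^2Q(A)\big).
\]
Suppose that $x$ lies in a bounded interval. Then $|Q|=O(r^{-1/2}N)$, so $\log\Theta=-\Lambda(U(x)+o(1))$. By Taylor's formula,
\[
\nabla_z\log\Theta=-rU'\nabla_zY+\tfrac12r^2U'^2\nabla_zQ+r^2U'U''\frac QN\nabla_zY+O(1/n).
\]
In particular, $\nabla_z\log\Theta=-rU'\nabla_zY+o(r)$. The total jump rate is $O(N)$ and $\cL Y=O(rN)$. Hence, after summing against the rates, the last two terms in the display contribute $o(r^2N)$. We obtain
\[
\cL\Theta/\Theta=-rU'\cL Y+\tfrac12r^2U'^2(\cL Q+\Gamma Y)+o(r^2N).
\]
By Theorem~\ref{t:key}, this reads
\begin{equation}\label{e:Theta}
\cL\Theta/\Theta=r\Lambda\Big[\tfrac12\sigma^2x\,U'(x)\big(U'(x)-v(x)\big)+o(1)\Big].
\end{equation}

\emph{Lower bound.} Fix a small $\kappa>0$ and let $x_1=(1-\kappa)/b$. Choose $U$ with $U'=(1-\kappa)v$ on $[0,x_1]$ and $U'=0$ on $[1/b,\infty)$. For large $n$, we have $\cL\Theta\le0$ when $x\in[\kappa,x_1]$. When $x\ge x_1$, we have $\cL\Theta\le Cr\Lambda e^{-\Lambda(U(x_1)-o(1))}$, with $C$ depending on $U$; indeed, $\cL\Theta=0$ for $x>1/b+1$. Start from $V$ and stop when $x\le\kappa$. Dynkin's formula gives
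\[
\P[\tau^V\le t]\le(1+Cr\Lambda t)\,e^{-\Lambda(U(x_1)-U(\kappa)-o(1))}.
\]
As $\kappa\to0$, $U(x_1)-U(\kappa)\to1/(b\sigma^2)$, and the lower bound follows.

\emph{Upper bound.} We have $\E|\xi^V_{1/r}|\le n\vartheta_{1/r}\le CN$. So there is a constant $K>1/b$ such that $x\le K$ at time $1/r$ with probability at least $1/2$. Choose $U$ with $v^++\kappa\le U'\le v^++2\kappa$ on $[0,K+1]$. By \eqref{e:Theta}, there is $c_\kappa>0$ such that $e^{-c_\kappa r\Lambda t}\Theta(\xi^A_t)$ is a submartingale until $x$ leaves $(\kappa,K+1)$.

Fix $t_*$ with $c_\kappa t_*>U(K+1)$. Start from any set with $x\le K$, and let $\pi$ be the probability of reaching $x\le\kappa$ by time $t_*/r$. Optional stopping gives
\[
e^{-\Lambda(U(K)+o(1))}\le\pi e^{o(\Lambda)}+2e^{-\Lambda(U(K+1)-o(1))}.
\]
Since $U(K+1)>U(K)$, we get $\pi\ge e^{-\Lambda(U(K)+o(1))}$.

A set with $x\le\kappa$ has at most $C\kappa N$ vertices. By the Harris inequality, it dies within time $1/r$ with probability at least $(1-\vartheta_{1/r})^{C\kappa N}\ge e^{-C\kappa\Lambda}$. As $U(K)\le1/(b\sigma^2)+2\kappa K$, we conclude that
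\[
\P[\tau^V\le(t_*+2)/r]\ge\exp\big(-\Lambda(1/(b\sigma^2)+C\kappa+o(1))\big).
\]
Repeating the attempt in successive time intervals proves the upper bound.
\end{proof}

\subsection{Estimates on the tree.}
Let $w_1=\rho^{1/6}$. Below, $\lambda$ belongs to a small neighbourhood $\cJ$ of $\lambda_1$, and all constants are uniform on $\cJ$.

\begin{lem}\label{l:moments}
For $w\in\{w_0,w_1\}$, the following hold.
\begin{itemize}
\item[(i)] $\sum_yp_t(x,y)w^{|yz|}\le Ce^{-ct}w^{|xz|}$.
\item[(ii)] $\E W_w(\xi^x_t,\xi^y_t)\le Ce^{rt}w^{|xy|}$.
\item[(iii)] If $rt\le1$ and $k\ge1$, the expected number of pairs in $\xi_t$ at distance at most $k$ is at most $Cke^{rt}$.
\item[(iv)] If $t\ge1$ and $|r|t\le1$, then, summing over distinct $x,y,z\in\xi_t$,
\[
\E\sum1\le Ct^2,\qquad\E\sum w^{|xy|}\le Ct,\qquad\E\sum w^{\operatorname{diam}\{x,y,z\}}\le C.
\]
\end{itemize}
\end{lem}

\begin{proof}
(i) Let $l$ be a level function on $\T$: each vertex has one neighbour one level lower and $d$ neighbours one level higher. The quantity $e_t=\E\sum_{y\in\xi_t}w^{l(y)-l(o)}$ is submultiplicative in $t$. Its growth rate $\phi_\lambda(w)=\lim e_t^{1/t}$ satisfies
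\[
\phi_{\lambda_1}(w)<1\qquad\text{for }1/d<w<1 .
\]
This follows from $\phi_{\lambda_1}(1)=1$ and \cite[Propositions I.4.27(a) and I.4.44(a)]{lig}. So $e_{t_0}<1$ for some $t_0$. By continuity in $\lambda$, $e_t\le Ce^{-ct}$ on a neighbourhood of $\lambda_1$. Now choose $l$ with $l(x)-l(z)=|xz|$, and use $w^{|yz|}\le w^{l(y)-l(z)}$. We shrink $\cJ$ so that $|r|\le c$ on it.

(ii) By (i), $\sum_{x,y}\chi_s(u;x,y)w^{|xy|}\le Ce^{-2cs}$, so the case $x=y$ follows from \eqref{e:split}. Again by (i), $\sum_u\chi_s(u;x,y)\le Ce^{-2cs}w^{|xy|}$. The general case then follows from \eqref{e:merge}.

(iii) By \eqref{e:split}, the expected number is at most
\[
m_t+Ce^{rt}\int_0^t\min(e^{rs},w^{-k}e^{-cs})\,ds .
\]

(iv) Infection paths to three distinct points can be chosen to form a tree with two splittings, at times $t-s_1<t-s_2$. Suppose that $x$ is the point that splits off first. By the BK inequality, this case has probability at most the integral over $s_2<s_1<t$ of
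\[
\lambda\sum_{u,u'}\sum_{v\sim u}p_{t-s_1}(o,u)\big[p_{s_1}(u,x)p_{s_1-s_2}(v,u')+p_{s_1}(v,x)p_{s_1-s_2}(u,u')\big]\chi_{s_2}(u';y,z).
\]
The sum of this expression over $x,y,z$ is at most $C$. By (i), it is at most $Ce^{-cs_2}$ with the weight $w^{|yz|}$, and at most $Ce^{-cs_1}$ with the weight $w^{|xy|}$ or $w^{|xz|}$. Integrating gives the three bounds.
\end{proof}

Additivity and Lemma~\ref{l:moments}(ii) give
\begin{equation}\label{e:semi}
[P_tq]\le Ce^{rt}[q].
\end{equation}
We also have
\begin{equation}\label{e:schur}
W(A,A)\le C|A|.
\end{equation}
This is the Schur test with the function $d^{-l/2}$, because $\sum_{y:|xy|=k}d^{(l(x)-l(y))/2}\le(k+1)d^{k/2}$ and $w_0<d^{-1/2}$.

The next lemma produces isolated infections. It starts from the free-branch argument of Pemantle \cite{pem}.

\begin{lem}\label{l:isolated}
For each $\kappa\in(0,1)$ there is $c_\kappa>0$ with the following property. For every finite $A\subset\T$, there are $A_0\subset A$ with $|A_0|\ge|A|/4$ and distinct vertices $(z_x)_{x\in A_0}$ such that
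\[
\P\Big[\xi^A_1=\xi_1^{A\setminus\{x\}}\cup\{z_x\},\ \ W\big(\{z_x\},\xi_1^{A\setminus\{x\}}\big)\le\kappa\Big]\ge c_\kappa\qquad(x\in A_0).
\]
\end{lem}

\begin{proof}
In the subtree spanned by $A$, all leaves belong to $A$, and there are fewer vertices of degree at least $3$ than leaves. So for at least half of the $x\in A$, some component of $\T\setminus\{x\}$ contains no point of $A$. These components are disjoint for distinct $x$. By \eqref{e:schur}, at least $|A|/4$ of these $x$ also satisfy $W(\{x\},A)\le C$. They form $A_0$.

For $x\in A_0$, take a geodesic $x=x_0,\dots,x_L=z_x$ into the free component. Consider the event that, during $[0,1]$, the only marks and arrows touching this geodesic are successive arrows $x_0\to x_1,\dots,x_{L-1}\to x_L$, followed by recoveries at $x_0,\dots,x_{L-1}$. Its probability is bounded below in terms of $L$.

On this event, $\xi_1^{A\setminus\{x\}}=A'$ and $\xi^A_1=A'\cup\{z_x\}$, where $A'$ is obtained by running the process from $A\setminus\{x\}$ with the geodesic deleted. The set $A'$ is independent of the event and avoids the free component. By Lemma~\ref{l:moments}(i),
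\[
\E W(\{z_x\},A')=w_0^L\,\E W(\{x\},A')\le Cw_0^L.
\]
Take $L$ large and apply Markov's inequality.
\end{proof}

We will twice need to deduce closeness of gradients from closeness of values. The next lemma holds on any graph.

\begin{lem}\label{l:grad}
Let $A$ be finite, $\kappa\in(0,1]$ and $M>0$. Suppose that, on the subsets of $\bar A$, we have $|f|\le\kappa^2M$ and $|\nabla_x\nabla_yf|\le k(x,y)$ for $x\ne y$, where $k\ge0$ and $\sum_{x,y\in\bar A}k(x,y)\le M$. Then $\sum_{x\in\bar A}|\nabla_xf(A)|\le6\kappa M$.
\end{lem}

\begin{proof}
Let $S$ be the set of $x\in\bar A$ at which $\nabla_xf(A)$ has a given sign. Form $S'$ by keeping each point of $S$ independently with probability $\kappa$. Flipping the points of $S'$ one at a time gives
\[
\Big|\E f(A\triangle S')-f(A)-\kappa\sum_{x\in S}\nabla_xf(A)\Big|\le\kappa^2M .
\]
Hence $\sum_{x\in S}|\nabla_xf(A)|\le3\kappa M$.
\end{proof}

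Finally, observe that $|\nabla_xH_t(A)|=\E|\xi^x_t\setminus\xi_t^{A\setminus\{x\}}|$. Fix $t$. By finite speed of propagation, restricting $A$ and the graph to $\B_R(x)$ changes this quantity by an amount that tends to $0$ as $R\to\infty$. The convergence is uniform in $A$, in $\lambda\in\cJ$ and in the $(d+1)$-regular graph. In particular, at $\lambda_1$, the local function $q_{t,R}$ defined by
\begin{equation}\label{e:localF}
F(A)=\omega_o(A)\,\big(\nabla_oH_t(A\cap\B_R(o))\big)^2
\end{equation}
satisfies $\|q_{t,R}-\Gamma H_t\|\to0$ as $R\to\infty$.

\begin{proof}[Proof of Proposition~\ref{p:tree}]
Write $\hat P_t=e^{-rt}P_t$.

\medskip\noindent\emph{Step 1: an eigenfunction.}
For $\lambda\in\cJ$, let $h_\lambda$ be a pointwise subsequential limit of $t^{-1}\int_0^te^{-rs}H_s\,ds$. By \eqref{e:msz} and \eqref{e:semi}, we have $[h_\lambda]\le C$, $h_\lambda(\{o\})\ge1$ and $\hat P_th_\lambda=h_\lambda$. Like $H_s$, the function $h_\lambda$ is increasing and submodular.

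Let $Df(A)=\sum_{x\in A}|\nabla_xf(A)|$. Apply Lemma~\ref{l:isolated} with $\kappa$ so small that $[h_\lambda]\kappa\le1/2$. For $x\in A_0$,
\[
|\nabla_xh_\lambda(A)|=e^{-r}\,\E\big[h_\lambda(\xi^A_1)-h_\lambda(\xi_1^{A\setminus\{x\}})\big]\ge e^{-r}c_\kappa/2 .
\]
Using submodularity for the first inequality below, we obtain
\begin{equation}\label{e:hlower}
h_\lambda(A)\ge Dh_\lambda(A)\ge c|A|,\qquad\Gamma h_\lambda(A)\ge c|A| .
\end{equation}

\noindent\emph{Step 2: a Harnack inequality.}
Suppose that $q\ge0$, $[q]\le M$ and $q(\{o\})\ge\delta>0$. Call $z\in B$ isolated if $W(\{z\},B\setminus\{z\})\le\delta/(2M)$. Remove the isolated points of $B$ and put them back one at a time. Each one increases $q$ by at least $\delta/2$, so $q(B)$ is at least $\delta/2$ times their number. Lemma~\ref{l:isolated} then gives
\begin{equation}\label{e:harnack}
\hat P_1q\ge c(\delta,M)\,h_\lambda .
\end{equation}

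Now let $[q]\le1$. Let $\overline M_t$ and $\underline M_t$ be the supremum and infimum of $\hat P_tq/h_\lambda$ over nonempty sets. They are bounded by \eqref{e:hlower}; the first is nonincreasing and the second nondecreasing. The functions $\overline M_th_\lambda-\hat P_tq$ and $\hat P_tq-\underline M_th_\lambda$ are nonnegative and have bounded seminorms. Their values at $\{o\}$ add up to at least $\overline M_t-\underline M_t$.

If this gap is at least $2\delta$, then \eqref{e:harnack} applies to one of the two functions, and the gap decreases by at least $c(\delta)>0$ by time $t+1$. Consequently there is a number $\av q_\lambda$ with
\begin{equation}\label{e:erg}
\|\hat P_tq-\av q_\lambda h_\lambda\|\to0,\qquad\text{uniformly over }[q]\le1\text{ and }\lambda\in\cJ .
\end{equation}
By the construction of $h_\lambda$, we have $\av{\,|\cdot|\,}_\lambda=1$. The functional is positive, so $|\av q_\lambda|\le\|q\|$. As $\|\hat P_tq\|\le C\|q\|$, the functional and the convergence extend to $\bar\cQ$.

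\medskip\noindent\emph{Step 3: proof of (i)--(iv).}
By the monotone coupling, changing the parameter from $\lambda_1$ to $\lambda$ changes $P_tq$ by at most $[q]\,|m_t(\lambda)-m_t(\lambda_1)|$ in norm. For fixed $t$, this tends to $0$ as $\lambda\to\lambda_1$. With \eqref{e:erg}, it follows that $h_\lambda\to h:=h_{\lambda_1}$ in norm, and that $\av q_\lambda\to\av q:=\av q_{\lambda_1}$ uniformly over $[q]\le1$. This proves (i).

By Lemma~\ref{l:grad} and \eqref{e:schur}, the maps $\Gamma$ and $D$ are uniformly continuous for $\|\cdot\|$ on sets of bounded seminorm. At $\lambda_1$, therefore, $\Gamma H_t\to\Gamma h$ and $DH_t\to Dh$. We saw above that $\Gamma H_t$ is a limit of local functions, and the same argument applies to $DH_t$. So $\Gamma h,Dh\in\bar\cQ$. By \eqref{e:hlower}, $\av{\Gamma h}>0$ and $\av{Dh}>0$. This proves (ii).

For (iii), use the identity
\[
\Var q(\xi_t)=\int_0^tP_s\Gamma(P_{t-s}q)(\{o\})\,ds .
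\]
The functions $e^{-2ru}\Gamma(P_uq)$ are bounded in norm. By (i) and the continuity of $\Gamma$, they tend to $\av q^2\Gamma h$ as $u\to\infty$ and $\lambda\to\lambda_1$, where $\Gamma h$ is computed at $\lambda_1$. By (i) again, $\hat P_s\Gamma h(\{o\})\to\sigma^2a$. Since $\E q(\xi_t)$ is bounded, (iii) follows.

For (iv), $h$ is harmonic at $\lambda_1$, so its total rates of increase and decrease there are both equal to $Dh$. At parameter $\lambda$, we therefore have $\cL h=(\lambda/\lambda_1-1)Dh$. Apply $\av\cdot_\lambda$ to $P_1h-h=\int_0^1P_s\cL h\,ds$, using $\av{P_sq}_\lambda=e^{rs}\av q_\lambda$. This yields
\[
r(\lambda)\av h_\lambda=(\lambda/\lambda_1-1)\av{Dh}_\lambda .
\]
Since $\av h=1$, we get $\alpha=\av{Dh}/\lambda_1>0$.

\medskip\noindent\emph{Step 4: proof of (v).}
We have $\cL h_\lambda=rh_\lambda$, and the increments of $h_\lambda$ are bounded. By \eqref{e:hlower}, there is $c_1>0$ such that
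\[
\cL e^{-yh_\lambda}\ge(-ry+c_1y^2)\,h_\lambda e^{-yh_\lambda}\qquad(0\le y\le1).
\]
Shrink $\cJ$ so that $r\le c_1$, and let $y_t\in(0,1]$ solve $y'=ry-c_1y^2$ with $y_0=1$. Then $s\mapsto\E\exp(-y_{t-s}h_\lambda(\xi_s))$ is nondecreasing on $[0,t]$. Hence
\[
c\,\vartheta_t\le\E\big[1-e^{-h_\lambda(\xi_t)}\big]\le Cy_t .
\]
Finally, $1/y_t=e^{-rt}+c_1(1-e^{-rt})/r$.
\end{proof}

\subsection{From the tree to the graph.}
We first estimate what is lost in the coupling $\zeta_t\subset\xi^B_t$. For nonempty $A\subset V$ of density $\beta$, and for $B=\{o\}$, let
\[
\Delta_t(A)=n\,\E\big|\{z\in\xi_t\setminus\zeta_t:g(z)\in A\}\big| .
\]
By radial symmetry, $\sum_{z:\,g(z)\in A}p_t(v,z)$ depends on $g$ only through $g(v)$. We denote it by $\psi_t(g(v))$. The function $\psi_t$ on $V$ is bounded by $m_t$ and has mean $\beta m_t$. Let $\Pi_s$ be the expected number of pairs in $\xi_s$ at distance at most $\ell+1$.

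\begin{lem}\label{l:loss}
On a good graph, for any $\lambda\le2\lambda_1$,
\[
\Delta_t(A)\le C\int_0^t\Big(\beta m_{t-s}\,\E|\xi_s|^2+(\log n)^4\,\Pi_s\max\psi_{t-s}\Big)ds .
\]
\end{lem}

\begin{proof}
Follow an infection path to a point of $\xi_t\setminus\zeta_t$ until it first leaves $\zeta$. This happens at an ignored arrow $u\to v$. Just before that arrow, $\xi$ contains $u$ and some $v'\ne v$ with $g(v')=g(v)$. By the Markov property,
\[
\Delta_t(A)\le n\lambda\int_0^t\E\sum_{u,v'\in\xi_s}\ \sum_{v\sim u,\,v\ne v'}\mathbf 1_{\{g(v)=g(v')\}}\,\psi_{t-s}(g(v))\,ds .
\]
Recall that $\xi_s$ is independent of $g$. For $|vv'|>\ell$, use \eqref{e:mix} and the mean of $\psi_{t-s}$. For $|vv'|\le\ell$, use (G2).
\end{proof}

For finite $B\subset\T$ and $A\subset V$, let $\Phi_B(A)=n\P[g(B)\cap A\ne\emptyset]$. Note that $\Phi_{\{o\}}(A)=|A|$. In the next statement, $H_s$ and $P_s$ refer to the finite graph.

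\begin{prop}[Key estimate]\label{p:key}
Fix $K\ge1$.
\begin{itemize}
\item[(i)] For each $\delta\in(0,1/2]$ there is $t_0$ such that the following holds for large $n$. For every $A$ with $|A|\le KN$, there is $y\in[c|A|,C|A|]$ with
\[
\big|H_s(A)-y-s(ry-by^2/n)\big|\le C_K\delta^2N\qquad(t_0\le s\le2\delta/\eta).
\]
\item[(ii)] For each finite $B\subset\T$,
\[
\lim_{s\to\infty}\limsup_{n\to\infty}\ \max_{|A|\le KN}\frac1N\Big|P_s\Phi_B(A)-\frac{h(B)}aH_s(A)\Big|=0 .
\]
\end{itemize}
\end{prop}

\begin{proof}
We may assume that $A\ne\emptyset$. Its density satisfies $1/n\le\beta\le K\eta$.

\medskip\noindent\emph{Step 1: passing to the tree.}
By duality, $P_s\Phi_B(A)$ is $n$ times the probability that the process on $G$ started from $g(B)$ meets $A$ at time $s$. The coupling gives
\[
0\le n\P[g(\xi_s)\cap A\ne\emptyset]-H_s(A)\le\Delta_s(A).
\]
By \eqref{e:mix} and Lemma~\ref{l:moments}(i), $\max\psi_u\le C\min(1,\beta+ne^{-cu})$ when $|r|u\le1$. For $1\le s\le2\delta/\eta$, we have $\beta s\le K$ and $s^2\le4\delta^2n$. So Lemma~\ref{l:loss}, \eqref{e:second} and Lemma~\ref{l:moments}(iii) yield
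\begin{equation}\label{e:step1}
\Delta_s(A)\le C\beta s^2+C(\log n)^5(\beta s+\log n)\le C_K\delta^2N+o(N).
\end{equation}
For fixed $B$ and $s$, the proof of Lemma~\ref{l:loss}, using only (G2), shows that
\begin{equation}\label{e:step1B}
P_s\Phi_B(A)=n\P[g(\xi^B_s)\cap A\ne\emptyset]+O((\log n)^4).
\end{equation}
The error term also covers the event that $g$ is not injective on $B$.

\medskip\noindent\emph{Step 2: the probability that $g(S)$ meets $A$.}
Fix $R\ge1$ and give the vertices of $\T$ independent uniform labels. Let $S\subset\T$ be finite. For $x\in S$, let $\iota_x$ be the indicator that $g(x)\in A$ and that $x$ has the smallest label in $S\cap\B_R(x)\cap g^{-1}(A)$. Let $Z=\sum_{x\in S}\iota_x$. Then $Z\ge1$ exactly when $g(S)$ meets $A$, so
\begin{equation}\label{e:bonf}
Z-\binom Z2\le\mathbf 1_{\{g(S)\cap A\ne\emptyset\}}\le Z-\binom Z2+\binom Z3 .
\end{equation}
We have $\E Z=\beta f(S)$, where
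\[
f(S)=\sum_{x\in S}\P[\iota_x=1\mid g(x)\in A].
\]
The function $f$ depends on $A$ and on the graph. However, it is local with range $R$, and $\|f\|\le1$ and $[f]\le C_R$. Proposition~\ref{p:tree} therefore applies to it uniformly.

For distinct $x,y$ with $|xy|\le R$, we have $\iota_x\iota_y=0$. For $R<|xy|\le3R$, we bound $\E\iota_x\iota_y$ by \eqref{e:mix}. For $|xy|>3R$, (G1) gives $|\operatorname{Cov}(\iota_x,\iota_y)|\le C\beta\rho^{|xy|/3}$. Since $\rho^{k/3}\le w_1^Rw_1^k$ for $k>R$,
\begin{equation}\label{e:pairs}
\big|\E Z(Z-1)-\beta^2f(S)^2\big|\le(C_R\beta^2+C\beta w_1^R)\,W_{w_1}(S,S).
\end{equation}
The same bounds show that
\begin{equation}\label{e:pairs2}
\E Z(Z-1)\le\beta^2|S|^2+C\beta w_1^RW_{w_1}(S,S).
\end{equation}

Next consider three points $x_1,x_2,x_3$, at distances $k_1,k_2,k_3$ from their median $u$. Given the restriction of $g$ to $\B_1(u)$, the events $\{g(x_i)\in A\}$ are independent. Write their conditional probabilities as $\beta+e_i$. Then $\E e_i=0$ and $|e_i|\le1$, and (G1) gives $\|e_i\|_2\le C\rho^{k_i}\sqrt\beta$. Expanding the product,
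\[
\P[g(x_1),g(x_2),g(x_3)\in A]\le\beta^3+C\beta^2\sum_{i<j}\rho^{|x_ix_j|}+C\beta\rho^{\operatorname{diam}\{x_1,x_2,x_3\}} .
\]
Only triples with all distances larger than $R$ contribute to $\binom Z3$. Take $S=\xi_s$ with $1\le s\le2\delta/\eta$. By Lemma~\ref{l:moments}(iv),
\begin{equation}\label{e:triples}
\E\binom Z3\le C\beta\big(\beta^2s^2+(\beta s+1)w_1^R\big).
\end{equation}

\noindent\emph{Step 3: proof of (i).}
Choose $R$ with $w_1^R\le\delta^2$. Recall that $\beta s\le2K\delta$ and $\beta\to0$. Combining \eqref{e:step1}, \eqref{e:bonf}, \eqref{e:pairs}, \eqref{e:triples} and Lemma~\ref{l:moments}(ii), we get for large $n$
\[
\Big|H_s(A)-|A|\,\E f(\xi_s)+\frac{|A|^2}{2n}\,\E[f(\xi_s)^2]\Big|\le C_K\delta^2N .
\]
We have $|r|s\le2\delta$ and $|\av f|\le1$. So Proposition~\ref{p:tree}(i) and (iii) provide $t_0$ such that, for $t_0\le s\le2\delta/\eta$ and large $n$,
\[
\E f(\xi_s)=a\av f(1+rs)+O(\delta^2),\qquad\E[f(\xi_s)^2]=a\sigma^2\av f^2s+O(\delta s).
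\]
Since $b=\sigma^2/(2a)$, the desired estimate holds with $y=a\av f|A|$.

It remains to bound $a\av f$ from below. For large $n$, we have $\beta|\B_R(o)|\le1$. Then, by \eqref{e:mix}, the conditional mean of $|S\cap\B_R(x)\cap g^{-1}(A)|$ given $g(x)\in A$ is at most $CW_{w_1}(\{x\},S)$. Jensen's inequality gives
\[
f(S)\ge c\sum_{x\in S}\frac1{W_{w_1}(\{x\},S)} .
\]
At $\lambda_1$, the Cauchy--Schwarz inequality then yields
\[
\E f(\xi_s)\ge c\,m_s^2/\E W_{w_1}(\xi_s,\xi_s)\ge c .
\]
Letting $s\to\infty$ gives $a\av f\ge c$, with $c$ independent of $R$ and $K$.

\medskip\noindent\emph{Step 4: proof of (ii).}
Take $S=\xi^B_s$ with $s$ fixed. By \eqref{e:step1B}, \eqref{e:pairs2}, Lemma~\ref{l:moments}(ii) and the bound $0\le Z-\mathbf 1_{\{Z\ge1\}}\le\binom Z2$,
\[
\big|P_s\Phi_B(A)-|A|\,\E f(\xi^B_s)\big|\le C_{K,B}\,w_1^RN+o(N),
\]
where $C_{K,B}$ does not depend on $s$. By Proposition~\ref{p:tree}(i), $\E f(\xi^B_s)-\av fh(B)\to0$ as $n\to\infty$ and then $s\to\infty$, uniformly in $A$. Compare with the case $B=\{o\}$, and let $R\to\infty$.
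\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:key}]
Fix $K\ge1$ and a small $\delta>0$. We first construct functions that satisfy the required estimates, up to small errors, for $|A|\le KN$. Apply Proposition~\ref{p:key}(i) with $(d+2)K$ in place of $K$, so that it covers all subsets of $\bar A$. Fix $t\ge t_0$ such that $\|\Gamma H_t-\Gamma h\|\le\delta$ on $\T$ at $\lambda_1$. On the finite graph, define
\[
Y=\frac1T\int_t^{t+T}H_s\,ds,\qquad T=\delta/\eta .
\]
Then $Y$ is increasing, and $|\nabla_xY|\le\sup_{s\le t+T}m_s\le C$ for large $n$. By Proposition~\ref{p:key}(i), both $Y$ and $H_s$, for any $s\in[t,t+T]$, are within $C_K\delta N$ of $y$. In particular,
\begin{equation}\label{e:Ylower}
Y(A)\ge c|A|-C_K\delta N .
\end{equation}
Since $\cL H_s=\partial_sH_s$, the same proposition gives
\begin{equation}\label{e:Ydrift}
\cL Y=(H_{t+T}-H_t)/T=rY-bY^2/n+O_K(\delta)\,\eta N .
\end{equation}

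We now estimate $\Gamma Y$. We have $|\nabla_x\nabla_{x'}H_s|\le\E|\xi^x_s\cap\xi^{x'}_s|$ for $x\ne x'$. For $s\le t+T$, duality and the coupling give
\begin{align*}
\sum_{x,x'\in\bar A}\E|\xi^x_s\cap\xi^{x'}_s|&=\sum_{z\in V}\E|\xi^z_s\cap\bar A|^2\\
&\le n\,\E\sum_{u,u'\in\xi_s}\mathbf 1_{\{g(u),g(u')\in\bar A\}}\le C_KN .
\end{align*}
The last step uses \eqref{e:mix}, \eqref{e:second} and Lemma~\ref{l:moments}(ii). Lemma~\ref{l:grad}, applied to $Y-H_t$, shows that $|\Gamma Y-\Gamma H_t|\le C_K\sqrt\delta N$.

Let $q=q_{t,R}$ and $F$ be as in \eqref{e:localF}, and define
\[
q^G(A)=n\,\E F\big(g^{-1}(A)\cap\B_R(o)\big).
\]
By (G2), $g$ is injective on $\B_{R+1}(o)$ for all but $O((\log n)^4)$ values of $g(o)$. By the observation preceding \eqref{e:localF}, we can fix $R$ so large that, for large $n$,
\[
|\av q-\sigma^2|\le2\delta,\qquad|\Gamma H_t(A)-q^G(A)|\le C_K\delta N .
\]
Since $F(\emptyset)=0$, we can write $F(S)=\sum_B\gamma_B\mathbf 1_{\{S\cap B\ne\emptyset\}}$, where $B$ runs over the nonempty subsets of $\B_R(o)$. Then $q^G=\sum_B\gamma_B\Phi_B$. On $\T$, symmetry and duality give $P_sq(\{o\})=\sum_B\gamma_BH_s(B)$. Letting $s\to\infty$ at $\lambda_1$, we find $a\av q=\sum_B\gamma_Bh(B)$. So by Proposition~\ref{p:key}(ii), there is a fixed $t'\ge t$ such that, for large $n$,
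\[
P_{t'}q^G=\av qH_{t'}+O(\delta)N=\sigma^2Y+O_K(\delta)N .
\]
Set $Q=\int_0^{t'}P_sq^G\,ds$. Its increments are bounded by a constant independent of $n$, and $\cL Q=P_{t'}q^G-q^G$. Hence
\begin{equation}\label{e:Yqv}
\Gamma Y+\cL Q=\sigma^2Y+O_K(\sqrt\delta)N .
\end{equation}

Finally, for each integer $j$, take $K=j$, and take $\delta$ so small that the coefficients of $N$ and $\eta N$ in the errors of \eqref{e:Ylower}, \eqref{e:Ydrift} and \eqref{e:Yqv} are at most $1/j$. Let $j=j(n)\to\infty$ slowly enough that these estimates hold and that $|\nabla_xQ|\le\eta^{-1/2}$. This gives \eqref{e:drift}, \eqref{e:qv} and $Y(A)\ge c|A|-o(N)$, uniformly over $|A|\le KN$, for every fixed $K$. Since $Y$ is increasing, $Y(A)\le KN$ then implies $|A|\le CKN$ for large $n$.
\end{proof}

\section{Subcritical regime}\label{s:sub}

Theorem~\ref{t:fixed}(a) and Theorem~\ref{t:window}(a) both follow from the next statement, the latter because $r\sim\alpha\eps_n$.

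\begin{prop}
Suppose that $\lambda=\lambda_n<\lambda_1$ is constant or tends to $\lambda_1$, and that $\Lambda=r^2n\to\infty$. Then, along any sequence of good graphs, $|r|\tau^V/\log\Lambda\to1$ in probability.
\end{prop}

\begin{proof}
When $\lambda$ is constant, we allow $C$ to depend on it. In both cases,
\[
\vartheta_s\le C|r|e^{rs}\ \ \text{if }|r|s\ge1,\qquad\E|\xi_s|^2\le Ce^{rs}/|r|,\qquad\Pi_s\le Ce^{rs}\log n .
\]
Near $\lambda_1$, these bounds are Proposition~\ref{p:tree}(v), \eqref{e:second} and Lemma~\ref{l:moments}(iii). For constant $\lambda$, they follow from \eqref{e:msz} and \eqref{e:second}.

Fix $\kappa\in(0,1)$, and first let $t=(1+\kappa)|r|^{-1}\log\Lambda$. By the Markov property at time $t/2$ and duality,
\[
\P[\tau^V>t]\le\vartheta_{t/2}\,\E|\xi^V_{t/2}|\le n\vartheta_{t/2}^2\le C\Lambda^{-\kappa}.
\]

Now let $t=(1-\kappa)|r|^{-1}\log\Lambda$ and $Z=\sum_{x\in V}|\xi^x_t|$. Then $\E Z=nm_t-\Delta_t(V)$. We have $t/|r|=o(n)$ and $t=O(\sqrt n)$, so Lemma~\ref{l:loss} gives
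\[
\Delta_t(V)\le Cte^{rt}\big(|r|^{-1}+(\log n)^5\big)=o(ne^{rt}).
\]
Hence $\E Z\ge ne^{rt}/2$ for large $n$. Applying \eqref{e:merge} on the finite graph with $F=1$, and bounding all moments by those on $\T$, we get
\[
\Var Z\le n\,\E|\xi_t|^2+Cn\int_0^tm_s^2\,\E|\xi_{t-s}|^2\,ds\le Cne^{rt}/r^2 .
\]
By Chebyshev's inequality,
\[
\P[\tau^V\le t]=\P[Z=0]\le\frac C{r^2ne^{rt}}=C\Lambda^{-\kappa}.\qedhere
\]
\end{proof}

\end{document}
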